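\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Opt}{\mathrm{OPT}}
\DeclareMathOperator{\cp}{cp}

\title{Adaptivity Gaps for Stochastic Minimization with General Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many problems in stochastic optimization have the following form. Each of $n$ requests is given one of $q$ configurations, the chosen configuration produces a random outcome, and the objective is a monotone subadditive function of all outcomes, such as a monotone norm of the resulting loads. For maximization, a polylogarithmic adaptivity gap was conjectured by Gupta, Nagarajan and Singla and proved by Li, Liu and Zhang. For minimization, such bounds were known only for special classes of norms.

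\medskip
We determine the adaptivity gap for minimization. It is $O(\log n\cdot\log(nq))$ for every monotone subadditive cost, all outcome distributions and all feasibility constraints. It can be $\Omega(\log^2 n)$ for a monotone norm with $q\le n$ and no side constraints. The upper bound follows from a new comparison inequality for tangent sequences. We also obtain efficient algorithms for minimizing the expected makespan of precedence-constrained jobs with arbitrary independent size distributions. Against the optimal adaptive policy, we give an $O(\log m)$-approximation on $m$ related machines, where the previous guarantee was $O(\sqrt m)$, and an $O(\frac{\log m}{\log\log m})$-approximation for moldable jobs.
\end{abstract}

\section{Introduction}

We study \emph{stochastic configuration selection}. An instance has $n$ requests, each with $q$ configurations. Serving request $j$ in configuration $c$ produces a random \emph{outcome} $Z_j(c)$. Outcomes have known distributions and are independent across requests. A request is served at most once, and its outcome is seen only after its configuration has been fixed. The cost of a solution is $f(S)$, where $S$ is the set of triples $(j,c,Z_j(c))$ that it produces. We assume only that $f(\emptyset)=0$ and that $f$ is \emph{monotone} and \emph{subadditive}:
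\[
f(S)\le f(S\cup S')\le f(S)+f(S')\qquad\text{for all } S,S'.
\]
In the basic version all requests must be served. More generally, the instance may specify any family of \emph{feasible} sequences of request--configuration pairs. Here are three special cases.
\begin{itemize}[nolistsep]
\item[(i)] In \emph{minimum-norm load balancing}, an outcome is a vector in $\RR^m_{\ge0}$ of loads on $m$ resources, and the cost is $\|\sum_j Z_j(c_j)\|$. The norm is monotone, meaning that $0\le u\le v$ implies $\|u\|\le\|v\|$. The $\ell_\infty$-norm gives makespan and congestion minimization.
\item[(ii)] In the \emph{time--cost tradeoff problem}, the requests are the partially ordered activities of a project. A configuration has a price and a random duration. Subject to a budget, we minimize the length of the critical path, that is, the largest total duration of a chain.
\item[(iii)] In \emph{covering and network design}, an outcome is a random set of clients, and we pay for the cheapest set cover, or the cheapest rooted Steiner tree, for all clients that appear.
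\end{itemize}

An \emph{adaptive} policy picks the next request and its configuration in view of all earlier outcomes. A \emph{non-adaptive} policy commits to one feasible sequence at the start. The \emph{adaptivity gap} is the ratio of the best non-adaptive expected cost to the best adaptive one. Adaptive policies can be exponentially large, so many approximation algorithms both compute and compare to non-adaptive policies. A small gap justifies this restriction.

When the objective is to be \emph{maximized}, the gap is known up to $\log\log$ factors for general monotone norms, and it is polylogarithmic for subadditive functions~\cite{GNS17,LLZ25,RS26}. These results say nothing about minimization. There, the gap is $\Theta(\frac{\log m}{\log\log m})$ for the $\ell_\infty$-norm~\cite{GKNS21,EGMMZ23}, and polylogarithmic bounds for symmetric norms follow from~\cite{KMS24}. For a general monotone norm, and even for the critical path in (ii), we know of no earlier subpolynomial bound. Our goal is to determine the gap for general costs, and to compute good policies when the cost involves a critical path.

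\subsection{Our Results}

\noindent{\bf Main result.\ \ }
We give an upper bound for the whole class and a matching lower bound.

\begin{theorem}\label{thm_main}
The adaptivity gap of stochastic configuration selection is $O(\log n\cdot\log(nq))$, for every monotone subadditive cost and every family of feasible sequences. Conversely, for infinitely many $n$ there is an instance of minimum-norm load balancing with $q\le n$ and adaptivity gap $\Omega(\log^2 n)$.
\end{theorem}

Hence, with polynomially many configurations per request, the worst-case gap is $\Theta(\log^2n)$, both for monotone norms and for subadditive costs. The upper bound depends neither on the number of possible outcomes nor on the number of resources. In the lower bound, the only constraint is to serve all requests, and each configuration has two equally likely outcomes.

The upper bound is existential. It turns every $\alpha$-approximation of the best non-adaptive policy into an $O(\alpha\log n\log(nq))$-approximation of the best adaptive policy.

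\bigskip\noindent{\bf Scheduling with precedence constraints.\ \ }
For two scheduling problems we obtain efficient algorithms, with guarantees that are independent of $n$. In both, there are $n$ jobs with independent random sizes $X_j\ge0$, whose distributions are given as finite lists of values and probabilities. The jobs are partially ordered by $\prec$. A job may start once its predecessors have finished, and it then runs without interruption. A policy may use everything it has observed so far, and it minimizes the expected makespan. On \emph{related machines}, job $j$ takes time $X_j/s_i$ on a machine of speed $s_i$.

\begin{theorem}\label{thm_related}
For stochastic jobs with precedence constraints on $m$ related machines, a randomized polynomial-time algorithm computes a policy that is an $O(\log m)$-approximation of the optimal adaptive policy.
\end{theorem}

To our knowledge, the best previous guarantee for arbitrary distributions is $O(\sqrt m)$, by Jaffe's algorithm~\cite{Jaf80}, which never looks at job sizes. Theorem~\ref{thm_related} matches the bound of Chudak and Shmoys~\cite{CS99} for deterministic jobs. It is a factor $\log\log m$ away from the deterministic bound of Li~\cite{Li17}.

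A \emph{moldable} job runs on a number $\ell$ of the $m$ identical processors, where $\ell$ is chosen when the job starts. It takes time $t_j(\ell)X_j$ for a given positive function $t_j$. As usual, $t_j(\ell)$ is non-increasing and $\ell\, t_j(\ell)$ is non-decreasing in $\ell$.

\begin{theorem}\label{thm_moldable}
For stochastic moldable jobs with precedence constraints on $m$ processors, a randomized polynomial-time algorithm computes a policy that is an $O\big(\frac{\log m}{\log\log m}\big)$-approximation of the optimal adaptive policy.
\end{theorem}

\subsection{Technical Overview}

There is a standard way to remove adaptivity: run the adaptive policy on simulated outcomes, and then apply its decisions to the real ones. This gives two sequences of outcomes. The first steers the decisions and the second does not, but in each step they have the same distribution.

\begin{definition}[Tangent Sequences]
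Two sequences $U_1,\dots,U_n$ and $V_1,\dots,V_n$, adapted to a filtration $\cF_0\subseteq\dots\subseteq\cF_n$, are \emph{tangent} if, for every $t$, the conditional distributions of $U_t$ and $V_t$ given $\cF_{t-1}$ coincide. For $I\subseteq[n]$ we write $U_I=\{U_t:t\in I\}$ and $V_I=\{V_t:t\in I\}$.
\end{definition}

For maximization one needs to bound the value of the steering sequence by that of the other one. We need the reverse inequality. If the cost is a maximum of few linear functions, concentration and a union bound suffice. However, a partial order can have exponentially many chains, and a subadditive cost need not be a maximum of linear functions at all. Some loss is unavoidable.

\begin{example}\label{ex_tree}
Take a complete binary tree of depth $n$, and let $f(S)$ be the largest number of nodes of $S$ on a root--leaf path. Let $V_0$ be the root, and let $(U_t,V_t)$ be the two children of $V_{t-1}$ in random order. The sequences are tangent. No $U_t$ is an ancestor of another, so $f(U_{[n]})=1$. But $f(V_{[n]})=n$, which is logarithmic in the number of nodes.
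\end{example}

Our structural result is that, beyond the loss in this example, at most a factor $O(\log n)$ is lost.

\begin{theorem}\label{thm_tangent}
Let $E$ be a set of $N\ge2$ elements, and let $f:2^E\to\RR_{\ge0}$ be monotone and subadditive with $f(\emptyset)=0$. Any two tangent sequences of length $n\ge2$ with values in $E$ satisfy
\[
\EE\big[f(V_{[n]})\big]\le O\big(\log n\cdot\log(nN)\big)\cdot\EE\big[f(U_{[n]})\big].
\]
\end{theorem}

Call a set \emph{cheap} if its cost is below a given threshold, and suppose that $U_{[n]}$ is cheap. We cover $V_{[n]}$ by few cheap sets. To find one of them, we go backwards in time, delete the elements $U_t$ one by one, and insert $V_t$ whenever the set stays cheap. If $V_t$ is rejected, then it fails a test that $U_t$ passes. This test depends only on the past and on the accepted elements. Tangency makes many such failures exponentially unlikely, and few accepted elements can be guessed with few bits. So many elements must be accepted.

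The lower bound compresses a tree as in Example~\ref{ex_tree} by hashing. We use $\Theta(\log n)$ blocks of requests of doubling sizes, each of which costs a non-adaptive policy $\Omega(\log n)$. To make these costs add up, a configuration contains separate hashes of the history at several distances.

Theorem~\ref{thm_tangent} loses factors of $\log n$, so the scheduling results need a second argument. We fix for each job a speed that the optimal policy rarely exceeds. We then run the optimal policy on $O(\log m)$ independent inputs, and splice these into one input by taking each job size from a random run. The critical path of the spliced input can be charged to the critical paths of the runs. The exceptions are jobs that most runs process faster than we do. They form a $\frac1m$ fraction of the expected work, so we can pay for all of them.

\subsection{Related Work}

Adaptivity gaps became a standard tool with the work of Dean, Goemans and Vondr\'ak on stochastic knapsack~\cite{DGV08}. We discuss the results that are closest to ours.

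\medskip\noindent{\bf Load balancing.\ \ }
Constant-factor approximations of the best non-adaptive policy are known for the makespan~\cite{KRT00,GKNS21} and for $\ell_p$-norms~\cite{Mol19}. Ibrahimpur and Swamy~\cite{IS20} study symmetric norms against the same benchmark. The adaptivity gap of the makespan is $\Omega(\frac{\log m}{\log\log m})$~\cite{GKNS21}. Eberle, Gupta, Megow, Moseley and Zhou~\cite{EGMMZ23} introduce the model with vector-valued configurations and match this bound with an efficient algorithm. Their result gives a gap of $O(\frac{\log W}{\log\log W})$ for a maximum of $W$ nonnegative linear functions. For general norms, $W$ is exponential.

\medskip\noindent{\bf Probing and decoupling.\ \ }
Gupta, Nagarajan and Singla~\cite{GNS17} conjectured a polylogarithmic gap for stochastic probing with subadditive rewards. Li, Liu and Zhang~\cite{LLZ25} prove $O(\log^3n)$, and $O(\frac{\log^2n}{\log\log n})$ for monotone norms. Their proof, like Rubinstein's earlier work on downward-closed constraints~\cite{Rub16}, combines a greedy selection with a union bound over the few selected elements. We use this principle too. Our additions are the backward exchange between the two sequences and a supermartingale that treats them symmetrically. Rubinstein and Singla~\cite{RS26} prove a lower bound of $\Omega((\frac{\log n}{\log\log n})^2)$ for probing. Our lower bound shares with theirs the use of geometrically growing layers and of random codes similar to tree codes~\cite{Sch96}.

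Comparison of tangent sequences is a classical subject~\cite{Hit88,KW92}. Kesselheim, Molinaro and Singla~\cite{KMS24} prove a comparison with factor $O(p)$ for norms whose $p$th power is supermodular. They approximate symmetric norms by such norms, and conjecture that all monotone norms can be approximated in this way with polylogarithmic parameters. Theorem~\ref{thm_tangent} needs no such structure. Its factor depends on the number of values that the sequences take, and we remove this dependence for Theorem~\ref{thm_main} by symmetrization.

\medskip\noindent{\bf Scheduling.\ \ }
On identical machines, list scheduling is a $2$-approximation for the makespan under precedence constraints, even if sizes are unknown~\cite{Gra69}. For deterministic jobs on related machines, the ratio was improved from $O(\sqrt m)$~\cite{Jaf80} to $O(\log m)$~\cite{CS99} and $O(\frac{\log m}{\log\log m})$~\cite{Li17}. Deterministic moldable jobs admit a constant factor~\cite{LTW02}. We use the list scheduling rules of~\cite{CS99,LTW02}; our contribution is to relate their guarantees to an adaptive optimum. Earlier work on stochastic jobs with precedence constraints includes bounds for weighted completion time that depend on the coefficient of variation~\cite{SU05}, and bounds for preemptive exponential jobs under forest orders~\cite{CDFKS08}.

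\section{Configuration Selection with Subadditive Costs}

This section proves Theorem~\ref{thm_main}. We first establish the comparison inequality, then derive the upper bound from it, and finally construct the lower bound.

\subsection{Structure Theorem: Tangent Sequences Have Similar Costs}

We work in the setting of Theorem~\ref{thm_tangent} and put $\lambda=\log_2(2nN)$. Intervals such as $(s,t]$ consist of integers. The next lemma finds a large cheap part in every subsequence of $V$.

\begin{lemma}\label{lem_exchange}
Let $\cG\subseteq 2^E$ be closed under taking subsets, and let $0\le s\le n$. Conditioned on $\cF_s$, the following holds with probability at least $1-\frac1n$. If $U_{(s,n]}\in\cG$, then every $W\subseteq(s,n]$ has a subset $S$ with $V_S\in\cG$ and $|W|\le\lambda(|S|+1)$.
\end{lemma}

\begin{proof}
A \emph{guess} is a set $\Gamma\subseteq(s,n]\times E$. Let $\Gamma_{>t}$ be the set of all $e\in E$ with $(t',e)\in\Gamma$ for some $t'>t$. For a fixed guess, define
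\[
G_t^\Gamma=\big\{e\in E:\ U_{(s,t)}\cup\{e\}\cup\Gamma_{>t}\in\cG\big\},
\qquad
M^\Gamma=\prod_{t=s+1}^n\one[U_t\in G_t^\Gamma]\cdot\big(1+\one[V_t\notin G_t^\Gamma]\big).
\]
The set $G_t^\Gamma$ is determined by $\cF_{t-1}$. By tangency, the conditional expectation of the $t$th factor is at most
\[
\PP[U_t\in G_t^\Gamma\mid\cF_{t-1}]+\PP[V_t\notin G_t^\Gamma\mid\cF_{t-1}]=1 .
\]
Hence $\EE[M^\Gamma\mid\cF_s]\le1$. Moreover, $\sum_\Gamma(nN)^{-|\Gamma|}\le(1+\frac1{nN})^{nN}\le3$. Markov's inequality for $\sum_\Gamma(nN)^{-|\Gamma|}M^\Gamma$ shows that, with conditional probability at least $1-\frac1n$,
\begin{equation}\label{eq_guess}
M^\Gamma\le 3n\,(nN)^{|\Gamma|}\qquad\text{for all guesses }\Gamma .
\end{equation}
Fix a realization that satisfies \eqref{eq_guess} and $U_{(s,n]}\in\cG$. Given $W$, we construct $S$ by Algorithm~\ref{alg_exchange}.

\begin{algorithm}[ht]
\DontPrintSemicolon
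\caption{Backward Exchange}\label{alg_exchange}
$S\leftarrow\emptyset$\;
\For{$t=n,n-1,\dots,s+1$}{
  \If{$t\in W$ {\normalfont\bfseries and} $U_{(s,t)}\cup\{V_t\}\cup V_S\in\cG$}{
    $S\leftarrow S\cup\{t\}$\;
  }
}
\end{algorithm}

Just before $t$ is examined, we have $U_{(s,t]}\cup V_S\in\cG$. This holds for $t=n$ by assumption. It is preserved by the test if $t$ is added, and by closure under subsets otherwise. In particular, $V_S\in\cG$ at the end.

Consider the guess $\Gamma=\{(t,V_t):t\in S\}$ for the final set $S$. The invariant says that $U_t\in G_t^\Gamma$ for all $t\in(s,n]$. Every $t\in W\setminus S$ failed the test, so $V_t\notin G_t^\Gamma$. Thus $M^\Gamma\ge2^{|W|-|S|}$, and \eqref{eq_guess} gives
\[
|W|\le|S|\log_2(2nN)+\log_2(3n)\le\lambda(|S|+1).\qedhere
\]
\end{proof}

To pass to expectations, we must control rare but expensive elements. Let $U^*=\max_tf(\{U_t\})$ and $V^*=\max_tf(\{V_t\})$. We use a classical inequality (see~\cite{Hit88,KW92}), whose proof is recalled in Appendix~\ref{app_prob}.

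\begin{lemma}\label{lem_max}
We have $\EE[V^*]\le2\,\EE[U^*]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_tangent}]
Let $r=\lceil2\lambda\ln n\rceil$. We claim that, for every $\tau>0$,
\begin{equation}\label{eq_tail}
\PP\big[f(V_{[n]})>(r+2)\tau\big]\le\PP\big[f(U_{[n]})>\tau\big]+\PP[V^*>\tau]+\frac1n\,\PP\Big[V^*>\frac\tau n\Big].
\end{equation}
If $V^*\le\tau/n$, then $f(V_{[n]})\le\tau$. Otherwise, let $T$ be the first time with $f(\{V_T\})>\tau/n$. The event $\{T=s\}$ lies in $\cF_s$. On this event, we apply Lemma~\ref{lem_exchange} from time $s$ with $\cG=\{S\subseteq E:f(S)\le\tau\}$. Summed over $s$, the probability that $T=s$ and the statement of the lemma fails is at most the last term of \eqref{eq_tail}.

Suppose that it does not fail, and that $f(U_{[n]})\le\tau$ and $V^*\le\tau$. Then $U_{(T,n]}\in\cG$, and every singleton $\{V_t\}$ is in $\cG$. So every nonempty $W\subseteq(T,n]$ has a nonempty subset $S$ with $V_S\in\cG$ and $|W|\le\lambda(|S|+1)\le2\lambda|S|$. Start with $W=(T,n]$ and remove such subsets repeatedly. After $r$ rounds, at most $n(1-\frac1{2\lambda})^r<1$ indices remain. By subadditivity,
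\[
f(V_{[n]})\le f(V_{[1,T)})+f(\{V_T\})+f(V_{(T,n]})\le\tau+\tau+r\tau .
\]
This proves \eqref{eq_tail}. We integrate over $\tau$ and use Lemma~\ref{lem_max} together with $U^*\le f(U_{[n]})$:
\[
\frac{\EE[f(V_{[n]})]}{r+2}\le\EE[f(U_{[n]})]+2\,\EE[V^*]\le5\,\EE[f(U_{[n]})].\qedhere
\]
\end{proof}

\subsection{Upper Bound}

An instance can have arbitrarily many outcomes. We reduce their number to two per configuration by conditioning on a pair of samples.

\begin{lemma}\label{lem_upper}
For every adaptive policy there is a feasible non-adaptive policy whose expected cost is larger by a factor of at most $O(\log n\cdot\log(nq))$.
\end{lemma}

\begin{proof}
By fixing its random seed, we may assume that the policy is deterministic. For each request $j$, draw two copies $Z_j^0,Z_j^1$ of the vector $(Z_j(c))_{c\in[q]}$ and a fair bit $b_j$, all independently. Run the policy on the outcomes $Z_j^{b_j}$, and let $(j_t,c_t)$ be its $t$th decision. Define
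\[
U_t=(j_t,c_t,b_{j_t})\qquad\text{and}\qquad V_t=(j_t,c_t,1-b_{j_t}).
\]
If the policy has stopped before step $t$, let $U_t=V_t=\bot$. These values lie in a set $E$ of size $2nq+1$.

Condition on all the copies, so that only the bits are random. The function
\[
\tilde f(S)=f\big(\{(j,c,Z_j^b(c)):(j,c,b)\in S\}\big)
\]
on $2^E$ is monotone and subadditive. Let $\cF_t$ be generated by $U_1,\dots,U_t$. Then $\cF_{t-1}$ determines the $t$th decision, and $b_{j_t}$ is a fair bit given $\cF_{t-1}$, because $j_t$ has not been served before. So $U$ and $V$ are tangent. We apply Theorem~\ref{thm_tangent} and average over the copies to obtain
\[
\EE[\tilde f(V_{[n]})]\le O(\log n\cdot\log(nq))\cdot\EE[\tilde f(U_{[n]})].
\]
The expectation on the right is the cost of the adaptive policy. The outcomes $(Z_j^{1-b_j})_j$ have the correct distribution and are independent of $(Z_j^{b_j})_j$, which determines all decisions. Therefore the left side is an average of the expected costs of fixed feasible sequences, and one of them is no worse than the average.
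\end{proof}

\subsection{Lower Bound}

Let $h$ be a sufficiently large integer. Split the requests $1,\dots,n$ into consecutive blocks $T_1,\dots,T_h$ of sizes $n_i=2^{h+i}$, so that $4^h\le n<2\cdot4^h$. A request in $T_i$ has \emph{weight} $1/n_i$, and the total weight is $h$. Put
\[
D=\lceil2\log_2h\rceil\qquad\text{and}\qquad b_d=\Big\lceil\frac h{(d+1)^2}\Big\rceil\quad\text{for }d=0,\dots,D .
\]
A configuration consists of $D+1$ fields, where field $d$ has $b_d$ bits. Since $\sum_db_d\le\frac{\pi^2}6h+D+1\le2h$, there are $q\le4^h\le n$ configurations.

For $x\in\{0,1\}^n$ and $j\in T_i$, let $x^{j,0}=(x_1,\dots,x_{j-1})$. For $d\ge1$, let $x^{j,d}$ be the restriction of $x$ to the first $i-d$ blocks, which is empty if $d\ge i$. Given functions $g_{j,d}$ from such prefixes to $\{0,1\}^{b_d}$, define the configuration
\[
c_j(x)=\big(g_{j,0}(x^{j,0}),\dots,g_{j,D}(x^{j,D})\big).
\]
It depends only on $x_1,\dots,x_{j-1}$.

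Let $0\le d\le\min\{D,i-1\}$, and let $P$ be a set of bit strings indexed by the first $i-d$ blocks. A request $j\in T_i$ is a \emph{$d$-collision} of $P$ if some $x,y\in P$ satisfy $x^{j,d}\ne y^{j,d}$ and $g_{j,d}(x^{j,d})=g_{j,d}(y^{j,d})$. Random functions have few collisions; see Appendix~\ref{app_prob} for the calculation.

\begin{lemma}\label{lem_hash}
The functions $g_{j,d}$ can be chosen so that, for all $i$, $d$ and $P$ as above with $|P|\le h^2$, the $d$-collisions of $P$ in $T_i$ have total weight at most $8|P|(d+1)^22^{-d}/h$.
\end{lemma}

Fix such functions. A request $j$ is a \emph{conflict} of a set $Q\subseteq\{0,1\}^n$ if some $x,y\in Q$ satisfy $c_j(x)=c_j(y)$ and $x_j\ne y_j$. The important point in the next lemma is that the bound holds for all blocks together.

\begin{lemma}\label{lem_conflict}
If $1\le|Q|\le h^2$, then the conflicts of $Q$ have total weight at most $201|Q|/h$.
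\end{lemma}

\begin{proof}
Let $P_i$ be the set of restrictions of members of $Q$ to the first $i$ blocks, so $|P_0|=1$. Let $P_i'$ consist of the members of $P_i$ that agree with another member of $P_i$ on the first $i-1$ blocks. A member of $P_{i-1}$ with $a\ge2$ extensions contributes $a$ to $|P'_i|$ and $a-1$ to $|P_i|-|P_{i-1}|$. Therefore $\sum_i|P_i'|\le2|Q|$.

Consider a conflict $j\in T_i$ with witnesses $x,y$. Let $j'\le j$ be the first position where they differ, and say $j'\in T_{i'}$. There are three cases.

If $j'=j$, then $j$ corresponds to a branching node in the prefix tree of $Q$. There are fewer than $|Q|$ such nodes, so these conflicts have weight at most $|Q|2^{-h}\le|Q|/h$.

If $j'<j$ and $d=i-i'$ is less than $D$, then $j$ is a $d$-collision of $P'_{i'}$. Since $\sum_{d\ge0}(d+1)^22^{-d}=12$, Lemma~\ref{lem_hash} bounds the weight of these conflicts by
\[
\sum_{i'=1}^h\sum_{d\ge0}\frac{8|P'_{i'}|(d+1)^22^{-d}}h\le\frac{192|Q|}h .
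\]

If $i-i'\ge D$, then $j$ is a $D$-collision of $P_{i-D}$. Summed over all $h$ blocks, these conflicts have weight at most $8|Q|(D+1)^22^{-D}\le8|Q|/h$, because $2^D\ge h^2$ and $(D+1)^2\le h$.
\end{proof}

We can now define the instance. There is a resource for each triple $(j,c,b)\in[n]\times[q]\times\{0,1\}$, with unit vector $e_{j,c,b}$. Each request $j$ has an independent fair bit $x_j$, and $Z_j(c)=e_{j,c,x_j}$. Let $u(x)=\sum_je_{j,c_j(x),x_j}$ and
\[
\|v\|=\min\Big\{\sum_{x\in\{0,1\}^n}\alpha_x+\|\gamma\|_1\ :\ \alpha\ge0,\ \gamma\ge0,\ \sum_x\alpha_xu(x)+\gamma\ge|v|\Big\},
\]
where $|v|$ is taken coordinatewise. This function is absolutely homogeneous, subadditive, monotone, and at least $\|v\|_\infty$. So it is a monotone norm.

\begin{lemma}\label{lem_lower}
In this instance, some adaptive policy has cost at most $1$, and every non-adaptive policy has expected cost $\Omega(h^2)$.
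\end{lemma}

\begin{proof}
The adaptive policy serves the requests in order and gives $j$ the configuration $c_j(x)$. Its load vector is $u(x)$, which has norm at most $1$.

Consider fixed configurations $a_1,\dots,a_n$ with expected cost $C$. We have $C\ge1$, and we may assume $C\le h^2/9$. For every $x$, the load vectors under $x$ and under its complement add up to $v=\sum_j(e_{j,a_j,0}+e_{j,a_j,1})$. Hence $\|v\|\le2C$. Let $\alpha,\gamma$ attain $\|v\|$. Call $j$ \emph{regular} if $\gamma$ is at most $\frac12$ on both $(j,a_j,0)$ and $(j,a_j,1)$. At most $4C$ requests are not regular, and their weight is at most $4C\,2^{-h}\le1$.

Form $Q$ by sampling $\lceil8C\rceil$ strings independently, with probabilities proportional to $\alpha$. Then $|Q|\le9C\le h^2$. Let $j$ be regular and $b\in\{0,1\}$. The strings $x$ with $c_j(x)=a_j$ and $x_j=b$ carry $\alpha$-mass at least $\frac12$, out of a total of at most $2C$. So $Q$ misses all of them with probability at most $(1-\frac1{4C})^{8C}\le\exp(-2)$. It follows that $j$ is a conflict of $Q$ with probability at least $1-2\exp(-2)>0.7$.

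Thus the conflicts of some $Q$ have weight at least $0.7(h-1)\ge h/2$. Lemma~\ref{lem_conflict} gives $h/2\le201\cdot9C/h$, and so $C=\Omega(h^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_main}}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The upper bound is Lemma~\ref{lem_upper}. The lower bound follows from Lemma~\ref{lem_lower}, since $q\le n$ and $h=\Theta(\log n)$.
\end{proof}

\section{Scheduling with Precedence Constraints}

This section proves Theorems~\ref{thm_related} and~\ref{thm_moldable}. Both policies fix a \emph{mode} for each job in advance, namely a group of machines or a number of processors, and then use list scheduling. We first show that good modes exist and can be computed, and then treat the two problems.

Throughout, $m\ge2$, $\mu_j=\EE[X_j]$ and $\mu=\sum_j\mu_j>0$. We write $u\circ v$ for the coordinatewise product, and
\[
\cp(v)=\max\Big\{\sum_{j\in P}|v_j| : P\text{ is a chain of }\prec\Big\}
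\]
for the critical path norm. As the benchmark we fix any deterministic adaptive policy, and denote its expected makespan by $\Opt$. This suffices, because a randomized policy is a mixture of deterministic ones. We use one property of the benchmark: changing $X_j$ alone does not change anything that happens before $j$ starts, and so it does not change where $j$ runs.

\subsection{Splicing Independent Runs}

The next lemma says that deleting each coordinate of a random vector with small probability, without looking at that coordinate, cannot reduce its expected norm by much.

\begin{lemma}\label{lem_splice}
Let $X\in\RR^n_{\ge0}$ have independent coordinates, and let $\|\cdot\|$ be a monotone norm. For each $j$, let $A_j(x)\in\{0,1\}$ be a function that does not depend on $x_j$ and satisfies $\PP[A_j(X)=0]\le\varepsilon\le1$. Then, for every integer $L\ge1$,
\[
\EE\|X\|\le2L\cdot\EE\|A(X)\circ X\|+(4\varepsilon)^{L/2}\sum_{j=1}^n\|e_j\|\,\EE[X_j].
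\]
\end{lemma}

\begin{proof}
Let $X^1,\dots,X^L$ be independent copies of $X$, and let $\ell_1,\dots,\ell_n$ be independent and uniform in $[L]$. The spliced vector $Y$ with $Y_j=X_j^{\ell_j}$ is distributed as $X$. Define
\[
Y'_j=A_j(X^{\ell_j})\,Y_j\qquad\text{and}\qquad\varphi_j=\frac1L\sum_{\ell=1}^LA_j(X^\ell).
\]
Coordinatewise, $Y'\le\sum_\ell A(X^\ell)\circ X^\ell$. Hence $\EE\|Y'\|\le L\cdot\EE\|A(X)\circ X\|$.

Fix $j$, and condition on $Y_j$ and on all $X_i^\ell$ and $\ell_i$ with $i\ne j$. This determines $Y$. It also determines every $A_j(X^\ell)$, since $A_j$ ignores coordinate $j$. The index $\ell_j$ is still uniform, because the copies of $X_j$ are identically distributed. So the conditional expectation of $Y_j'$ is $Y_j\varphi_j$, and consequently $\EE[Y_j'\mid Y]=Y_j\,\EE[\varphi_j\mid Y]$. As $1\le2\varphi_j+\one[\varphi_j<\frac12]$, we get
\[
Y_j\le2\,\EE[Y_j'\mid Y]+Y_j\,\PP[\varphi_j<\tfrac12\mid Y].
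\]
Monotonicity, the triangle inequality and Jensen's inequality now give
\[
\EE\|Y\|\le2\,\EE\|Y'\|+\sum_j\|e_j\|\,\EE\big[Y_j\one[\varphi_j<\tfrac12]\big].
\]
Finally, $\varphi_j$ is independent of $Y_j$. The event $\varphi_j<\frac12$ requires more than half of $L$ independent events to occur, each of probability at most $\varepsilon$. Its probability is therefore at most $2^L\varepsilon^{L/2}=(4\varepsilon)^{L/2}$.
\end{proof}

In this proof each run shares a random $\frac1L$ fraction of its coordinates with $Y$. That such a weak correlation hardly affects likely events is also the idea behind reverse hypercontractivity~\cite{MOS13}.

\subsection{Choosing Modes}

Suppose that every job $j$ has at most $m$ modes. Mode $k$ has a \emph{price} $p_{jk}\ge0$ and a \emph{stretch} $\rho_{jk}\in[1,2m]$. For a vector of modes $\mathbf k=(k_1,\dots,k_n)$, let $\rho(\mathbf k)=(\rho_{jk_j})_j$ and
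\[
B(\mathbf k)=\sum_{j=1}^np_{jk_j}\mu_j+\EE\big[\cp(\rho(\mathbf k)\circ X)\big].
\]
In both applications, $B(\mathbf k)$ will bound the expected makespan of list scheduling. The benchmark uses modes that depend on $X$. We replace them by fixed ones.

\begin{lemma}\label{lem_modes}
For each job $j$, let $\kappa_j=\kappa_j(X)$ be a mode that is a function of the sizes of the other jobs. Suppose that
\begin{equation}\label{eq_three}
\EE\Big[\sum_jp_{j\kappa_j}X_j\Big]\le\beta\Lambda,\qquad
\EE\big[\cp(\rho(\kappa)\circ X)\big]\le\Lambda,\qquad
\EE\Big[\sum_j\rho_{j\kappa_j}X_j\Big]\le m\Lambda .
\end{equation}
Then, for every $\varepsilon\in(0,\frac1{16}]$, there is a fixed $\mathbf k$ with $B(\mathbf k)\le(\beta/\varepsilon+2L+2)\Lambda$, where $L=\big\lceil\frac{2\log m}{\log(1/(4\varepsilon))}\big\rceil$.
\end{lemma}

\begin{proof}
Let $r_j$ be the smallest number with $\PP[\rho_{j\kappa_j}\le r_j]\ge\varepsilon$. Among the modes of $j$ with stretch at most $r_j$, let $k_j$ have the lowest price. Then $\varepsilon p_{jk_j}\le\EE[p_{j\kappa_j}]$. Since $\kappa_j$ and $X_j$ are independent, the first term of $B(\mathbf k)$ is at most $\beta\Lambda/\varepsilon$.

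Let $A_j=\one[\rho_{j\kappa_j}\ge r_j]$. It does not depend on $X_j$, and $\PP[A_j=0]\le\varepsilon$ by the minimality of $r_j$. Moreover, $A_j\rho_{jk_j}\le\rho_{j\kappa_j}$. The last two bounds in \eqref{eq_three} therefore imply
\[
\EE\big[\cp(\rho(\mathbf k)\circ A\circ X)\big]\le\Lambda
\qquad\text{and}\qquad
\sum_j\rho_{jk_j}\mu_j\le\frac{m\Lambda}{1-\varepsilon}\le2m\Lambda .
\]
Apply Lemma~\ref{lem_splice} to the norm $v\mapsto\cp(\rho(\mathbf k)\circ v)$. As $(4\varepsilon)^{L/2}\le1/m$, the second term of $B(\mathbf k)$ is at most $(2L+2)\Lambda$.
\end{proof}

Next we minimize $B$ approximately. Plain sampling could miss rare large sizes, so we use importance sampling. A \emph{tilted sample} is generated as follows. Pick a job $j$ with probability $\mu_j/\mu$, and give it size $a$ with probability $a\,\PP[X_j=a]/\mu_j$. Draw all other sizes from their own distributions, and scale the vector so that its entries sum to $\mu$. Given tilted samples $x^1,\dots,x^R$, define
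\[
\widehat B(\mathbf k)=\sum_jp_{jk_j}\mu_j+\frac1R\sum_{r=1}^R\cp(\rho(\mathbf k)\circ x^r).
\]
The following estimate is proved in Appendix~\ref{app_prob}.

\begin{lemma}\label{lem_sample}
Let $R=\lceil8n^2m^2\ln(2m^{n+2})\rceil$. With probability at least $1-1/m^2$, every $\mathbf k$ satisfies $\frac12B(\mathbf k)\le\widehat B(\mathbf k)\le\frac32B(\mathbf k)$.
\end{lemma}

Minimizing $\widehat B$ has a linear relaxation. The variable $y_{jk}$ selects mode $k$ for job $j$, and $S_j^r$ is the start time of $j$ in sample $r$.
\begin{equation}\tag{LP}\label{eq_lp}
\begin{array}{rll}
\min\quad\sum_{j,k}p_{jk}\mu_jy_{jk}+\frac1R\sum_rC^r\\[2pt]
\text{s.t.}\quad\sum_ky_{jk}&=1&\quad\forall\,j\\[2pt]
S_j^r+x_j^r\sum_k\rho_{jk}y_{jk}&\le S_{j'}^r&\quad\forall\,r,\ \forall\,j\prec j'\\[2pt]
S_j^r+x_j^r\sum_k\rho_{jk}y_{jk}&\le C^r&\quad\forall\,r,\ \forall\,j\\[2pt]
y,\,S&\ge0
\end{array}
\end{equation}

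\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Mode Selection}\label{alg_modes}
draw $R$ independent tilted samples\;
compute an optimal solution $y$ of \eqref{eq_lp}\;
\For{each job $j$}{
  choose $k_j$ with $p_{jk_j}\le2\sum_kp_{jk}y_{jk}$ and $\rho_{jk_j}\le2\sum_k\rho_{jk}y_{jk}$\;
}
\end{algorithm}

\begin{lemma}\label{lem_compute}
Algorithm~\ref{alg_modes} runs in polynomial time. With probability at least $1-1/m^2$, its output satisfies $B(\mathbf k)\le6\min B$.
\end{lemma}

\begin{proof}
The program has polynomial size. By Markov's inequality, each of the two conditions on $k_j$ excludes modes of total $y$-value less than $\frac12$, so $k_j$ exists. The rounding at most doubles every price and every stretch, so $\widehat B(\mathbf k)$ is at most twice the value of \eqref{eq_lp}. That value is at most $\widehat B(\mathbf k^*)$ for a minimizer $\mathbf k^*$ of $B$. On the event of Lemma~\ref{lem_sample},
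\[
B(\mathbf k)\le2\widehat B(\mathbf k)\le4\widehat B(\mathbf k^*)\le6B(\mathbf k^*).\qedhere
\]
\end{proof}

\subsection{Related Machines}

Scale the speeds so that the largest is $1$, and let $K=\lfloor\log_2m\rfloor+1$. As in~\cite{CS99}, group $k\in[K]$ consists of the machines with speed in $(2^{-k},2^{1-k}]$. Let $\sigma_k$ be its total speed. The remaining machines have speeds below $1/m$, and so total speed less than $1\le\sigma_1$. We do not use them.

The modes of every job are the nonempty groups, with $p_{jk}=1/\sigma_k$ and $\rho_{jk}=2^k$. Our policy computes $\mathbf k$ by Algorithm~\ref{alg_modes}. Call a job \emph{available} if it has not started and all its predecessors have finished. Whenever job $j$ is available and a machine of group $k_j$ is idle, the policy starts $j$ on that machine, breaking ties arbitrarily.

\begin{lemma}\label{lem_related}
For related machines, list scheduling with modes $\mathbf k$ has expected makespan at most $B(\mathbf k)$. Moreover, $\min B=O(\log m)\cdot\Opt$.
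\end{lemma}

\begin{proof}
The first claim is the argument of~\cite{CS99}, applied to each realization. Start from a job that finishes last, and repeatedly move to a predecessor that finishes last. This gives a chain such that, at every time before the end, one of its jobs is running or available. The jobs of the chain run for a total time of at most $\cp(\rho(\mathbf k)\circ X)$. While $j$ is available, all machines of group $k_j$ are busy. Group $k$ is completely busy for a total time of at most $\sum_{j:k_j=k}X_j/\sigma_k$. Adding these bounds and taking expectations gives $B(\mathbf k)$.

For the second claim, let $C$ be the makespan of the benchmark. Let $\kappa_j$ be the group of the machine on which it runs $j$, with $\kappa_j=1$ if that machine is in no group. In both cases $j$ runs for time at least $\frac12\rho_{j\kappa_j}X_j$. These running times sum to at most $C$ along any chain and to at most $mC$ overall. So the last two bounds of \eqref{eq_three} hold with $\Lambda=2\,\Opt$. The jobs with $\kappa_j=k$ run on machines of total speed at most $2\sigma_k$, and hence have total size at most $2\sigma_kC$. So the first bound holds with $\beta=K$. Lemma~\ref{lem_modes} with $\varepsilon=\frac1{16}$ has $L=\lceil\log_2m\rceil$ and yields the claim.
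\end{proof}

\subsection{Moldable Jobs}

By rescaling $X_j$, we assume $t_j(m)=1$. Then $1\le t_j(\ell)\le m$ for all $\ell$. As in~\cite{LTW02}, we cap the number of processors per job. The modes are $k\in\{1,\dots,\lceil m/2\rceil\}$, with $\rho_{jk}=t_j(k)$ and $p_{jk}=2k\,t_j(k)/m$. Our policy computes $\mathbf k$ by Algorithm~\ref{alg_modes}, and starts an available job $j$ whenever $k_j$ processors are idle.

\begin{lemma}\label{lem_moldable}
For moldable jobs, list scheduling with modes $\mathbf k$ has expected makespan at most $B(\mathbf k)$. Moreover, $\min B=O\big(\frac{\log m}{\log\log m}\big)\cdot\Opt$.
\end{lemma}

\begin{proof}
Build a chain as in Lemma~\ref{lem_related}. Its jobs run for a total time of at most $\cp(\rho(\mathbf k)\circ X)$. While one of them is available, fewer than $\lceil m/2\rceil$ processors are idle, so more than $m/2$ are busy. This happens for a total time of at most $\frac2m\sum_jk_jt_j(k_j)X_j$. Taking expectations proves the first claim.

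Suppose that the benchmark has makespan $C$ and gives $\ell_j$ processors to job $j$. Let $\kappa_j=\min\{\ell_j,\lceil m/2\rceil\}$. Then $\kappa_jt_j(\kappa_j)\le\ell_jt_j(\ell_j)$, and so $\sum_j\kappa_jt_j(\kappa_j)X_j\le mC$. Since $\ell_j\le2\kappa_j$, we also have $t_j(\kappa_j)\le2t_j(\ell_j)$, and so $\cp(\rho(\kappa)\circ X)\le2C$. Thus \eqref{eq_three} holds with $\Lambda=2\,\Opt$ and $\beta=1$. Apply Lemma~\ref{lem_modes} with $\varepsilon=1/(16\sqrt{\log_2m})$. Then $\beta/\varepsilon=O(\sqrt{\log m})$ and $L=O(\frac{\log m}{\log\log m})$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm_related} and~\ref{thm_moldable}}

\begin{proof}
The samples of Algorithm~\ref{alg_modes} are independent of the actual job sizes. If the bound of Lemma~\ref{lem_compute} holds, then Lemmas~\ref{lem_related} and~\ref{lem_moldable} give the stated ratios. It fails with probability at most $1/m^2$. For any modes, list scheduling keeps some job running until the end, so its expected makespan is at most $\sum_j\rho_{jk_j}\mu_j\le2m\mu$. In the benchmark, each job $j$ occupies a machine for time at least $X_j$, so $\mu\le m\,\Opt$. Hence failures add at most $2\,\Opt$ to the expected makespan.
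\end{proof}

\section*{Conclusion}

With polynomially many configurations, the adaptivity gap of stochastic minimization is $\Theta(\log^2n)$ for monotone norms and for subadditive costs. For precedence-constrained jobs, we obtained efficient policies whose guarantees depend only on the number of machines. We do not know whether the ratio $O(\frac{\log m}{\log\log m})$ of~\cite{Li17} can be attained for stochastic jobs on related machines. It would also be interesting to determine the gap when there are no side constraints and $q$ is a constant, a case that our lower bound does not cover.

\appendix

\section{Probabilistic Estimates}\label{app_prob}

\begin{proof}[Proof of Lemma~\ref{lem_max}]
Fix $\theta>0$, and let $H=\{e\in E:f(\{e\})>\theta\}$. Let $\mathcal N_t\in\cF_{t-1}$ be the event that neither sequence has entered $H$ before time $t$. By tangency,
\[
\PP[V^*>\theta,\ U^*\le\theta]\le\sum_t\PP[\mathcal N_t,\ V_t\in H]=\sum_t\PP[\mathcal N_t,\ U_t\in H]\le\PP[U^*>\theta],
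\]
where the last step holds because the events in the second sum are disjoint. Thus $\PP[V^*>\theta]\le2\,\PP[U^*>\theta]$, and we integrate over $\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_hash}]
Choose all values of all functions independently and uniformly. Sets with fewer than two strings have no collisions. Fix $i$, $d$ and $2\le k\le h^2$, and put $a=2kn_{i-d}$. The first $i-d$ blocks contain fewer than $2n_{i-d}$ requests, so there are at most $2^a$ sets $P$ of size $k$.

Fix such a set $P$. Each $j\in T_i$ is a $d$-collision with probability at most $k^22^{-b_d}$. These events are independent, because they involve different functions. Let $r=\lceil4a/b_d\rceil$, so that $n_i/r\le2^db_d/(8k)$. The probability of at least $r$ collisions is at most
\[
\binom{n_i}r\big(k^22^{-b_d}\big)^r\le\Big(\frac38\,2^db_dk\,2^{-b_d}\Big)^r\le\big(h^52^{-b_d}\big)^r\le2^{-rb_d/2}\le2^{-2a}.
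\]
Here we used $\binom{n_i}r\le(3n_i/r)^r$, then $2^d\le2h^2$ and $b_d\le h$, and then $b_d\ge h/(D+1)^2\ge10\log_2h$, which holds for large $h$.

A union bound over $P$ leaves probability $2^{-a}\le2^{-2^h}$. There are at most $h^4$ triples $(i,d,k)$, so with positive probability no set $P$ has that many collisions. In this case the $d$-collisions of $P$ in $T_i$ have weight less than
\[
\frac{4a}{b_dn_i}=\frac{8k2^{-d}}{b_d}\le\frac{8k(d+1)^22^{-d}}h.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_sample}]
Before scaling, a tilted sample equals $x$ with probability $\PP[X=x]\cdot\|x\|_1/\mu$. The scaling multiplies $\cp(\rho(\mathbf k)\circ x)$ by $\mu/\|x\|_1$. Hence, for every fixed $\mathbf k$,
\[
\EE\big[\cp(\rho(\mathbf k)\circ x^r)\big]=\EE\big[\cp(\rho(\mathbf k)\circ X)\big].
\]
The entries of $x^r$ sum to $\mu$ and all stretches lie in $[1,2m]$. So $\cp(\rho(\mathbf k)\circ x^r)$ lies in $[\mu/n,\,2m\mu]$, and in particular $B(\mathbf k)\ge\mu/n$. By Hoeffding's inequality~\cite{Hoe63},
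\[
\PP\Big[|\widehat B(\mathbf k)-B(\mathbf k)|>\frac\mu{2n}\Big]\le2\exp\Big(-\frac R{8n^2m^2}\Big)\le m^{-n-2}.
\]
A union bound over the at most $m^n$ vectors $\mathbf k$ completes the proof.
\end{proof}

{\small
\begin{thebibliography}{EGMMZ23}

\bibitem[CDFKS08]{CDFKS08}
C.~Crutchfield, Z.~Dzunic, J.~T. Fineman, D.~R. Karger, and J.~Scott.
Improved approximations for multiprocessor scheduling under uncertainty.
In {\em SPAA}, 2008.

\bibitem[CS99]{CS99}
F.~A. Chudak and D.~B. Shmoys.
Approximation algorithms for precedence-constrained scheduling problems on parallel machines that run at different speeds.
{\em J. Algorithms}, 30(2):323--343, 1999.

\bibitem[DGV08]{DGV08}
B.~C. Dean, M.~X. Goemans, and J.~Vondr\'ak.
Approximating the stochastic knapsack problem: The benefit of adaptivity.
{\em Math. Oper. Res.}, 33(4):945--964, 2008.

\bibitem[EGMMZ23]{EGMMZ23}
F.~Eberle, A.~Gupta, N.~Megow, B.~Moseley, and R.~Zhou.
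Configuration balancing for stochastic requests.
In {\em IPCO}, 2023.

\bibitem[GKNS21]{GKNS21}
A.~Gupta, A.~Kumar, V.~Nagarajan, and X.~Shen.
Stochastic load balancing on unrelated machines.
{\em Math. Oper. Res.}, 46(1):115--133, 2021.

\bibitem[GNS17]{GNS17}
A.~Gupta, V.~Nagarajan, and S.~Singla.
Adaptivity gaps for stochastic probing: Submodular and XOS functions.
In {\em SODA}, 2017.

\bibitem[Gra69]{Gra69}
R.~L. Graham.
Bounds on multiprocessing timing anomalies.
{\em SIAM J. Appl. Math.}, 17(2):416--429, 1969.

\bibitem[Hit88]{Hit88}
P.~Hitczenko.
Comparison of moments for tangent sequences of random variables.
{\em Probab. Theory Related Fields}, 78:223--230, 1988.

\bibitem[Hoe63]{Hoe63}
W.~Hoeffding.
Probability inequalities for sums of bounded random variables.
{\em J. Amer. Statist. Assoc.}, 58(301):13--30, 1963.

\bibitem[IS20]{IS20}
S.~Ibrahimpur and C.~Swamy.
Approximation algorithms for stochastic minimum-norm combinatorial optimization.
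In {\em FOCS}, 2020.

\bibitem[Jaf80]{Jaf80}
J.~M. Jaffe.
Efficient scheduling of tasks without full use of processor resources.
{\em Theoret. Comput. Sci.}, 12(1):1--17, 1980.

\bibitem[KMS24]{KMS24}
T.~Kesselheim, M.~Molinaro, and S.~Singla.
Supermodular approximation of norms and applications.
In {\em STOC}, 2024. arXiv:2406.15180.

\bibitem[KRT00]{KRT00}
J.~Kleinberg, Y.~Rabani, and \'E.~Tardos.
Allocating bandwidth for bursty connections.
{\em SIAM J. Comput.}, 30(1):191--217, 2000.

\bibitem[KW92]{KW92}
S.~Kwapie\'n and W.~A. Woyczy\'nski.
{\em Random Series and Stochastic Integrals: Single and Multiple}.
Birkh\"auser, 1992.

\bibitem[Li17]{Li17}
S.~Li.
Scheduling to minimize total weighted completion time via time-indexed linear programming relaxations.
In {\em FOCS}, 2017. arXiv:1707.08039.

\bibitem[LLZ25]{LLZ25}
J.~Li, Y.~Liu, and Y.~Zhang.
Adaptivity gaps for stochastic probing with subadditive functions.
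arXiv:2504.15547, 2025.

\bibitem[LTW02]{LTW02}
R.~Lep\`ere, D.~Trystram, and G.~J. Woeginger.
Approximation algorithms for scheduling malleable tasks under precedence constraints.
{\em Internat. J. Found. Comput. Sci.}, 13(4):613--627, 2002.

\bibitem[Mol19]{Mol19}
M.~Molinaro.
Stochastic $\ell_p$ load balancing and moment problems via the $L$-function method.
In {\em SODA}, 2019.

\bibitem[MOS13]{MOS13}
E.~Mossel, K.~Oleszkiewicz, and A.~Sen.
On reverse hypercontractivity.
{\em Geom. Funct. Anal.}, 23(3):1062--1097, 2013.

\bibitem[RS26]{RS26}
A.~Rubinstein and S.~Singla.
Secretary, prophet, and stochastic probing via big-decisions-first.
arXiv:2604.00437, 2026.

\bibitem[Rub16]{Rub16}
A.~Rubinstein.
Beyond matroids: Secretary problem and prophet inequality with general constraints.
In {\em STOC}, 2016.

\bibitem[Sch96]{Sch96}
L.~J. Schulman.
Coding for interactive communication.
{\em IEEE Trans. Inform. Theory}, 42(6):1745--1756, 1996.

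\bibitem[SU05]{SU05}
M.~Skutella and M.~Uetz.
Stochastic machine scheduling with precedence constraints.
{\em SIAM J. Comput.}, 34(4):788--802, 2005.

\end{thebibliography}
}

\end{document}
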